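\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\wt}{\widetilde}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\let\om=\omega
\let\ga=\gamma
\let\Ga=\Gamma
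\let\de=\delta
\let\si=\sigma
\let\ep=\varepsilon
\let\phi=\varphi

\title[Plurisubharmonic functions and growth of groups]
{Plurisubharmonic functions and growth of fundamental groups:
quotients of complex Lie groups and Oka manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex manifold is called Liouville if every plurisubharmonic
function on it that is bounded above is constant. The main result
says that if a Galois covering of a Stein, compact K\"ahler or
quasi-projective manifold is Liouville, then every finitely
generated subgroup of the deck group has subexponential growth.
We give three applications. (1)~Every K\"ahler quotient $G/H$ of a
connected complex Lie group has virtually nilpotent fundamental
group, and the Barth--Otte theorem extends to all connected
complex Lie groups. (2)~The fundamental group of a Stein Oka
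manifold is amenable, so these manifolds do not realize all finite
homotopy types. (3)~The fundamental group of a projective Oka
manifold is virtually abelian, and a projective manifold covered
by $\CC^n$ is a finite \'etale quotient of an abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

A connected complex manifold is said to be \emph{Liouville} if
every plurisubharmonic (psh) function on it that is bounded above
is constant. The basic example is $\CC^n$. More generally, a
connected $n$-dimensional complex manifold $X$ is \emph{strongly
dominable} if each point of $X$ is the image of $0$ under a
holomorphic map $\CC^n\to X$ with invertible differential at~$0$.
Such maps lift to coverings, so every connected covering of a
strongly dominable manifold is Liouville. This applies to
connected complex Lie groups and their homogeneous spaces (use the
exponential map), to manifolds covered by $\CC^n$, and to Oka
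manifolds \cite{Fo}. We show that the Liouville property of a
covering limits the growth of its deck group.

The question comes from function theory on complex Lie groups.
Aristov \cite{Ar} described the holomorphic functions of
exponential type on a connected complex Lie group in terms of a
word length function. Along the exponential radical, which in the
solvable case is the obstruction to polynomial growth, these
functions reduce to polynomials. A stronger degeneration occurs
when the growth condition is replaced by invariance under a
subgroup. Two known examples show what to expect.

Let $G$ be the complex Heisenberg group and $\Ga$ its subgroup of
integer matrices. Then $\Ga$ has polynomial growth, and $G/\Ga$ is
a Stein manifold \cite{GH}.

Now let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$,
let $\lambda>1$ be its larger eigenvalue, and consider the
subgroup $\Ga=\Z^2\rtimes_A\Z$ of $G=\CC^2\rtimes_A\CC$. This
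subgroup has exponential growth. A holomorphic function invariant
under left translations by $\Ga$ has the form
$$
f(t,s)=\sum_{k\in\Z^2}c_k(s)e^{2\pi i\langle k,t\rangle},
\qquad c_k(s+1)=c_{Ak}(s).
$$
If $k\ne0$, the Cauchy estimates give
$|c_k(s)|\le C\exp(-c\lambda^{\operatorname{Re}s})$ on each
half-strip $\operatorname{Re}s\ge0$, $|\operatorname{Im}s|\le R$.
For large $R$ this forces $c_k=0$. So $f$ is constant along the
exponential radical $\CC^2$ (cf.~\cite{CL,HO}).

Our main result, Theorem~\ref{main}, shows that exponential growth
alone is responsible for this, and that no Lie group structure is
needed. In terms of coverings (Theorem~\ref{cover}) it reads:
\emph{if the deck group of a Galois covering of a Stein, compact
K\"ahler or quasi-projective manifold contains a finitely
generated subgroup of exponential growth, then the covering space
is not Liouville.} For Riemann surfaces this is contained in the
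theory of recurrent coverings due to Lyons--Sullivan and
Varopoulos \cite{LS,VSC}. That theory is linear and produces only
subharmonic functions in higher dimension. We combine instead a
Harnack inequality with a volume estimate for a Monge--Amp\`ere
obstacle problem. The first is akin to the lemma of Lelong used by
Skoda \cite{Sk} for the Serre problem. The second rests on the
work of Bedford and Taylor \cite{BT82,BT87}.

In Section~\ref{LIE} we deduce that \emph{a homogeneous space of a
connected complex Lie group that admits a K\"ahler metric has
virtually nilpotent fundamental group}. For solvable groups this
is due to Huckleberry and E.~Oeljeklaus \cite{HO} in the
holomorphically separable case, and to K.~Oeljeklaus and
Richthofer \cite{OR} in the K\"ahler case. For semisimple groups
it follows from theorems of Barth and Otte \cite{BO} and of
Berteloot and K.~Oeljeklaus \cite{BeO}. As far as I know, the
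mixed case was open. We also extend to all connected groups the
theorem of Barth and Otte on functions invariant under a Zariski
dense subgroup.

Sections~\ref{SPEC} and~\ref{OKA} are devoted to Oka manifolds.
The question of which homotopy types they can have goes back to
Gromov \cite{Gr}. Our result gives an obstruction in the Stein
case; for instance, no Stein Oka manifold is homotopy equivalent
to a wedge of two circles. In the projective case we prove that
the fundamental group is virtually abelian. This is a case of
Campana's abelianity conjecture, which Campana proved for linear
quotients of the fundamental group \cite{Ca}. It contains the
projective case of Iitaka's conjecture on manifolds covered by
$\CC^n$, which is known to follow from the abundance conjecture
\cite{Na,CHK}. Our proof does not use abundance.

We write $dd^c=i\partial\bar\partial$. A group generated by a
finite symmetric set $S\ni1$ has \emph{subexponential growth} if
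$|S^T|^{1/T}\to1$. Such a group is amenable and has no non-abelian
free subgroups. The identity component of a Lie group $G$ is
denoted by $G_0$.

\section{Groups acting on a Liouville manifold}\label{GROWTH}

Let $M$ be a connected complex manifold of dimension $n$ with a
K\"ahler form $\om$, not necessarily complete. Put
$\vol E=\int_E\om^n$. A function $u$ on an open subset of $M$ is
\emph{$\om$-psh} if $u+\phi$ is psh for each local potential
$\phi$ of~$\om$.

\begin{df}
We say that $M$ is \emph{$\om$-convex} if for every compact
$K\subset M$ and every $N>0$ there is a continuous $\om$-psh
function $v\colon M\to\R$ such that $v\le-N$ on $K$ and $v\ge0$
outside a compact set.
\end{df}

Clearly, $M$ is $\om$-convex if it has a continuous $\om$-psh
exhaustion function.

\begin{thm}\label{main}
Let $M$ be an $\om$-convex Liouville manifold. Let $\Ga$ be a
finitely generated group acting properly discontinuously on $M$ by
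holomorphic automorphisms that preserve $\om$. Then $\Ga$ has
subexponential growth.
\end{thm}

The proof is based on two lemmas. In both of them $V\Subset V'$
are fixed concentric open balls, relatively compact in a chart
of~$M$.

\begin{lm}\label{harnack}
Suppose that $M$ is Liouville. For every compact $K\subset M$ and
every $\de\in(0,1)$ there are $A\ge1$ and a connected relatively
compact open set $D\supset K\cup\overline V$ with the following
property. If $u\le0$ is a bounded $\om$-psh function on $D$ and
$\sup_Vu\le-A$, then
$$
\sup_Ku\le(1-\de)\sup_Vu.
$$
\end{lm}

\begin{proof}
Assume the contrary, and exhaust $M$ by an increasing sequence of
connected relatively compact open sets $D_j\supset K\cup\overline V$.
There are bounded $\om$-psh functions $u_j\le0$ on $D_j$ such that
$$
a_j:=-\sup_Vu_j\ge j,\qquad \sup_Ku_j>-(1-\de)a_j.
$$
The functions $v_j=u_j/a_j$ satisfy $v_j\le0$, $\sup_Vv_j=-1$ and
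$dd^cv_j\ge-\om/j$. By the compactness theorem for subharmonic
functions \cite[Th.~3.2.12]{Ho}, a subsequence converges in
$L^1_{\mathrm{loc}}(M)$ to a psh function $v\le0$. Since $M$ is
Liouville, $v$ is constant, and $v\le-1$ because $v_j\le-1$ on
$V$. The Hartogs lemma \cite[Th.~3.2.13]{Ho} gives
$\limsup_j\sup_Kv_j\le-1$ along this subsequence, a contradiction.
\end{proof}

\begin{lm}\label{volume}
Suppose that $M$ is $\om$-convex. There is $C>0$ such that for
every $N\ge1$ and every compact $L\subset M$ one can find an open
set $\Omega\supset L\cup\overline V$ and a bounded $\om$-psh
function $U\le0$ on $\Omega$ with
$$
U=-N\ \text{ on }V,\qquad \vol\{U<0\}\le CN^n.
$$
\end{lm}

\begin{proof}
Take a continuous $\om$-psh function $v$ such that $v\le-N$ on
$L\cup\overline{V'}$ and $v\ge0$ outside a compact set. Put
$\Omega=\{v<0\}$. Let $\mathcal F$ be the family of all $\om$-psh
functions $u\le0$ on $\Omega$ such that $u\le-N$ on $V$, and let
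$U$ be the upper semicontinuous regularization of
$\sup\mathcal F$. Since $V$ is open, $U\in\mathcal F$. Both $v$
and the constant $-N$ belong to $\mathcal F$, so
$U\ge\max(v,-N)$. For a bounded $\om$-psh function $u$, denote by
$\mu_u$ the Bedford--Taylor measure $(\om+dd^cu)^n$.

First, we claim that $\mu_U=0$ on the open set
$\{U<0\}\setminus\overline V$. Around any point of this set choose
balls $W\Subset W'\subset\Omega\setminus\overline V$ so small
that, for some $\ep>0$, we have $U\le-2\ep$ on $W'$ and $\om$ has
a potential $\phi$ on $W'$ with $|\phi|\le\ep$. By
\cite[Pr.~9.1]{BT82}, there is an $\om$-psh function $U'\ge U$ on
$\Omega$ such that $U'=U$ outside $W$ and $\mu_{U'}=0$ on $W$. The
maximum principle gives $U'+\phi\le-\ep$ on $W'$. Hence
$U'\in\mathcal F$, so $U'=U$, and the claim follows.

Now fix any $\ep>0$ and put $U_\ep=\max(U,-\ep)$. The function
$U_\ep-U$ vanishes outside the compact subset $\{v\le-\ep\}$ of
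$\Omega$, and
$$
\mu_{U_\ep}-\mu_U=dd^c\Bigl((U_\ep-U)\sum_{k=0}^{n-1}
(\om+dd^cU_\ep)^k\wedge(\om+dd^cU)^{n-1-k}\Bigr).
$$
So this signed measure has compact support and total mass zero. It
vanishes on $\{U>-\ep\}$ by the plurifine locality of the
Monge--Amp\`ere operator \cite{BT87}. Moreover,
$\mu_{U_\ep}=\om^n$ on the open set $\{U<-\ep\}$. Therefore
$$
\vol\{U<-\ep\}\le\mu_{U_\ep}\{U\le-\ep\}
=\mu_U\{U\le-\ep\}\le\mu_U(\overline V).
$$
Since $|U|\le N$ on $V'$, the Chern--Levine--Nirenberg inequality
\cite{BT82} gives $\mu_U(\overline V)\le CN^n$, where $C$ depends
only on $V$, $V'$ and $\om$. It remains to let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S\ni1$ be a finite symmetric generating set of $\Ga$. Fix
$\de\in(0,1)$ and take $A$ and $D$ from Lemma~\ref{harnack} for
$K=S\overline V$. Given a positive integer $T$, let $U$ be the
function from Lemma~\ref{volume} for
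$$
N=A(1-\de)^{-T},\qquad L=S^T\overline D.
$$
We show by induction on $k=0,\dots,T$ that
\begin{equation}\label{propag}
U\le-(1-\de)^kN\quad\text{on }\ga V\qquad(\ga\in S^k).
\end{equation}
This is clear for $k=0$. Suppose that it holds for some $k<T$, and
let $\ga\in S^k$. Then $U\circ\ga$ is a non-positive $\om$-psh
function on $D$ that does not exceed $-A$ on $V$. By
Lemma~\ref{harnack}, $U\le-(1-\de)^{k+1}N$ on $\ga K$. Since
$\ga K\supset\ga sV$ for all $s\in S$, the induction is complete.

It follows from \eqref{propag} that $U<0$ on $S^TV$. The number
$m$ of elements $\ga$ with $\ga V\cap V\ne\emptyset$ is finite,
and each point of $M$ lies in $\ga V$ for at most $m$
elements~$\ga$. Hence
$$
|S^T|\vol V\le m\vol\{U<0\}\le mCA^n(1-\de)^{-nT}.
$$
The constants $m$, $C$ and $A$ do not depend on $T$. Thus
$\lim|S^T|^{1/T}\le(1-\de)^{-n}$, and $\de$ is arbitrary.
\end{proof}

The advantage of $\om$-convexity over the usual pseudoconvexity is
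that it passes to coverings.

\begin{lm}\label{lift}
Let $\pi\colon M\to X$ be a connected covering. If $X$ is
$\om$-convex, then $M$ is $\pi^*\om$-convex.
\end{lm}

\begin{proof}
Fix a compact $K\subset M$ and $N>0$. There is a continuous
$\om$-psh function $v$ on $X$ such that $v\le-N$ on $\pi(K)$ and
$v>0$ outside a compact set $L$. Choose finitely many balls $W_i$,
relatively compact in charts of $X$, and smooth functions
$\eta_i\ge0$ compactly supported in $W_i$, such that
$\sum\eta_i\le1$ with equality on a neighbourhood $O$ of $L$. For
each component $W$ of each $\pi^{-1}(W_i)$, let $\eta_W$ be the
lift of $\eta_i$ to $W$, extended by zero.

Lift a complete Riemannian metric from $X$ to $M$, and fix
$x_0\in M$. Let $\rho\colon[0,\infty)\to[0,1]$ be a smooth
function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For
$R>0$ put
$$
\chi=\sum_Wc_W\eta_W,\qquad c_W=\rho(\dist(x_0,W)/R).
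$$
Then $\chi$ is smooth with compact support, $0\le\chi\le1$, and
$\chi=1$ on $K$ for large $R$. The diameters of the sets $W$ are
uniformly bounded, so $|c_W-c_{W'}|=O(1/R)$ whenever $W$ meets
$W'$. On $\pi^{-1}(O)$ we have $\sum_Wdd^c\eta_W=0$. Hence
$N\,dd^c\chi\le\pi^*\om$ on $\pi^{-1}(O)$ for large $R$.

The function $\max(v\circ\pi,-N\chi)$ is therefore $\pi^*\om$-psh
on $\pi^{-1}(O)$, and it equals $v\circ\pi$ outside $\pi^{-1}(L)$.
It is at most $-N$ on $K$ and is non-negative outside the support
of~$\chi$.
\end{proof}

\begin{thm}\label{cover}
Let $M\to X$ be a Galois covering such that $M$ is Liouville.
Suppose that one of the following conditions holds.

\emph{(1)} $X$ is K\"ahler and $M$ is Stein.

\emph{(2)} $X$ is K\"ahler and has a continuous psh exhaustion
function; for example, $X$ is Stein or compact K\"ahler.

\emph{(3)} $X$ is the complement of an analytic subset in a
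compact K\"ahler manifold.

\noindent Then every finitely generated subgroup of the deck group
has subexponential growth.
\end{thm}

\begin{proof}
By Theorem~\ref{main}, it suffices to find a K\"ahler form $\om$
on $X$ such that $M$ is convex with respect to the lift of $\om$.
In case~(1) any K\"ahler form will do. The same is true in
case~(2), by Lemma~\ref{lift}. In case~(3) we may assume, after
blowing up, that $X$ is the complement of the zero set of a
section $s$ of a Hermitian line bundle on a compact K\"ahler
manifold $(\overline X,\om)$. For small $\ep>0$ the function
$-\ep\log|s|^2$ is an $\om$-psh exhaustion of $X$, and
Lemma~\ref{lift} applies again.
\end{proof}

\section{K\"ahler quotients of connected complex Lie groups}\label{LIE}

In this section, K\"ahler metrics on homogeneous spaces are not
assumed to be invariant. Note that a holomorphically separable
homogeneous space is K\"ahler. Indeed, by homogeneity, global
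holomorphic functions give local coordinates at every point, so a
suitable series $\sum|f_j|^2$ is strictly psh.

\begin{thm}\label{homog}
Let $G$ be a connected complex Lie group and $H$ a closed complex
subgroup. If $G/H$ admits a K\"ahler metric, then $\pi_1(G/H)$ and
its quotient $H/H_0$ are finitely generated and virtually
nilpotent.
\end{thm}

We use the following standard facts. A simply connected complex
Lie group is Stein and linear \cite{MM,HN}. The commutator
subgroup of a connected complex Lie subgroup of $\GL_m(\CC)$ is
algebraic (Chevalley). An extension of a virtually solvable group
by a virtually solvable group is virtually solvable. We first
treat two special cases of the theorem; the second one is the
result of \cite{OR} mentioned in the introduction.

\begin{lm}\label{twocases}
Suppose that $G/H$ is K\"ahler.

\emph{(A)} If $H$ is discrete, then $H$ is virtually solvable.

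\emph{(B)} If $G$ is solvable, then $\pi_1(G/H)$ is finitely
generated and virtually nilpotent.
\end{lm}

\begin{proof}
(A) The universal covering of $G/H$ is a simply connected complex
Lie group, so it is Stein and Liouville. By Theorem~\ref{cover},
$\pi_1(G/H)$ has no non-abelian free subgroups. The same holds for
its quotient $\Ad H$, which is then virtually solvable by the Tits
alternative \cite{Ti}. The kernel of $\Ad$ is central, so $H$ is
virtually solvable.

(B) The universal covering of $G/H$ is biholomorphic to $\CC^n$
(see \cite{HO}), and $\pi_1(G/H)$ is polycyclic \cite{Mos}. By
Theorem~\ref{cover}, this group has subexponential growth. A
polycyclic group of subexponential growth is virtually nilpotent
\cite{Wo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homog}]
We may assume that $G$ is simply connected. Then
$\pi_1(G/H)=H/H_0$, and we can regard $G$ as a subgroup of
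$\GL_m(\CC)$.

First, we show that $H/H_0$ is virtually solvable. Let $N$ be the
normalizer in $G$ of the Lie algebra $\fh$ of $H$; it contains
$H$. The orbit $N_0/(H\cap N_0)$ is immersed in $G/H$, so it is
K\"ahler. This orbit is the quotient of the connected complex Lie
group $N_0/H_0$ by the discrete subgroup $(H\cap N_0)/H_0$. By
Lemma~\ref{twocases}(A), the latter is virtually solvable.

Further, $N\cap(G,G)$ is an algebraic group, so its image in
$N/N_0$ is finite. Hence $N/N_0$ has finite commutator subgroup.
The centralizer of that subgroup is nilpotent and has finite
index. Thus $H/(H\cap N_0)$, which embeds in $N/N_0$, is virtually
solvable, and so is $H/H_0$.

Next, we pass to a solvable subgroup. Let $H_1$ be the normalizer
in $H$ of a Borel subalgebra of $\fh$. All Borel subalgebras are
conjugate under $H_0$, so $H=H_1H_0$. The group $H_1\cap H_0$ is a
Borel subgroup of $H_0$ and hence is solvable. Therefore $H_1$ is
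virtually solvable.

Let $R$ be the radical of $G$. The Zariski closure of the image of
$H_1$ in the semisimple algebraic group $G/R$ has solvable
identity component. So a subgroup $H_2$ of finite index in $H_1$
lies in the preimage $B$ of a Borel subgroup of $G/R$. The group
$B$ is connected and solvable, and its orbit $B/(B\cap H)$ in
$G/H$ is K\"ahler. By Lemma~\ref{twocases}(B), the group of
components of $B\cap H$ is finitely generated and virtually
nilpotent. Its image in $H/H_0$ contains the image of $H_2$, and
so has finite index.
\end{proof}

Denote by $\fg_\infty$ the intersection of the lower central
series of the Lie algebra $\fg$ of $G$, and by $G_\infty$ the
corresponding integral subgroup. It follows from
\cite[Sect.~3]{Ar} that $\fg_\infty$ is the sum of a Levi
subalgebra and the ideal that defines the exponential radical. The
next result explains the second example in the introduction. For
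semisimple $G$ and holomorphic functions, it is due to Barth and
Otte \cite{BO}.

\begin{thm}\label{barthotte}
Let $G$ be a connected complex Lie group and $\Ga$ a subgroup such
that $\Ad\Ga$ and $\Ad G$ have the same Zariski closure. Then
every analytic hypersurface in $G$ and every meromorphic function
on $G$ that is invariant under right translations by $\Ga$ is
invariant under $G_\infty$. In particular, if $G=(G,G)$, then all
$\Ga$-invariant meromorphic functions are constant.
\end{thm}

\begin{proof}
It suffices to consider a hypersurface $D$, since the result can
then be applied to the level sets of a function. The stabilizer
$J=\{g:Dg=D\}$ is a closed subgroup containing $\Ga$. Its Lie
algebra $\fj$ consists of the left-invariant holomorphic vector
fields tangent to $D$, so $J$ is a complex subgroup.

We check that $G/J$ is K\"ahler by the usual smoothing argument
(cf.~\cite{OR}). For a smooth function $\chi\ge0$ on $G$ with
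compact support, consider the average of currents of integration
$$
\om_\chi=\int_G\chi(g)\,[gD]\,dg.
$$
It is the lift of a smooth closed semipositive $(1,1)$-form on
$G/J$. If $\xi\notin\fj$, then the positive measure obtained by
evaluating $[D]$ on the left-invariant field $\xi$ is non-zero.
Hence, at any given point, $\om_\chi$ is positive on $\xi$ as soon
as $\{\chi>0\}$ is large enough. Choose $\chi_k$ so that the sets
$\{\chi_k>0\}$ increase to $G$. For sufficiently small $c_k>0$,
the sum $\sum c_k\om_{\chi_k}$ defines a K\"ahler form on $G/J$.

By Theorem~\ref{homog}, $J/J_0$ is virtually nilpotent. The
subspace $\fj$ is $\Ad\Ga$-invariant, so it is an ideal, and $J_0$
acts trivially on $\fg/\fj$. Thus the image of $\Ga$ in
$\GL(\fg/\fj)$ is virtually nilpotent. So is its Zariski closure,
which contains the image of the connected group $G$. Therefore
$\fg/\fj$ is nilpotent, that is, $\fg_\infty\subset\fj$.
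\end{proof}

\section{Amenable fundamental groups of special manifolds}\label{SPEC}

In the projective case, subexponential growth can be improved by
means of Campana's theory. A projective manifold $X$ is
\emph{special} if there is no $p\ge1$ for which $\Omega_X^p$ has an
invertible subsheaf $L$ of Iitaka dimension $\kappa(L)\ge p$. We
need the following results from \cite[Sects.~2, 5, 7, 8]{Ca}.

(S1) Blow-ups with smooth centres and finite \'etale coverings of a
special manifold are special.

(S2) If $\dim X=n$ and some holomorphic map $\CC^n\to X$ has
invertible differential at a point, then $X$ is special.

(S3) If $X$ is special, then the image of each finite-dimensional
complex representation of $\pi_1(X)$ is virtually abelian.

(S4) If $X$ is special, then the Albanese map $X\to A$ is
surjective, has connected fibres, and has fibres with a reduced
component outside a subset of codimension at least~$2$ in~$A$.

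By \cite[Lem.~1.5]{No}, (S4) implies that the sequence
\begin{equation}\label{exact}
\pi_1(\Phi)\to\pi_1(X)\to\pi_1(A)\to1
\end{equation}
is exact for a general fibre $\Phi$. We also use the theorem of
Campana and Claudon \cite{CC} that a very general fibre $\Phi$ is
itself special.

\begin{thm}\label{amen}
If $X$ is a special projective manifold, then every amenable
quotient of $\pi_1(X)$ is virtually abelian.
\end{thm}

The main step is the following proposition. The idea of obtaining
a fibration of general type from a harmonic map into a Hilbert
space is due to Mok \cite{Mok1,Mok2}, and Step~2 below is a version
of Ueno's theorem on subvarieties of tori \cite{Ue}. We give a
full proof of the statement in the form we need.

\begin{pr}\label{propT}
Let $X$ be a special projective manifold such that $b_1=0$ for all
finite \'etale coverings of $X$. Then $\pi_1(X)$ has Kazhdan's
property~\emph{(T)}.
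\end{pr}

\begin{proof}
Suppose not. Put $n=\dim X$, and let $\wt X$ be the universal
covering. By the theorem of Mok \cite{Mok1} and Korevaar--Schoen
\cite{KS}, there are an affine isometric action of $\pi_1(X)$ on a
real Hilbert space and a non-constant equivariant map $h$ from
$\wt X$ to this space that is harmonic for a K\"ahler metric
lifted from $X$. On $X$, the form $dd^ch$ is exact and primitive,
with values in a flat Hilbert bundle. It vanishes by the Stokes
theorem and the Hodge--Riemann relations. Integrating $\partial h$,
we get a non-constant holomorphic map
$$
F\colon\wt X\to\cH
$$
to a complex Hilbert space, equivariant for an action of
$\pi_1(X)$ by complex affine isometries. We may assume that $\cH$
is the closed affine span of $F(\wt X)$. Denote by $\Ga$ the image
of $\pi_1(X)$ in the isometry group of $\cH$, and by $\tau$ the
linear part of the action.

By (S3) and the assumption on $b_1$, each finite-dimensional
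representation of a finite index subgroup of $\Ga$ has finite
image. This has the following consequence.
\begin{itemize}
\item[$(*)$] \emph{If a finite-dimensional subspace
$\cN\subset\cH$ is $\tau$-invariant under a subgroup of finite
index, then $\cN=0$.}
\end{itemize}
Indeed, a smaller subgroup of finite index acts trivially on
$\cN$. The forms $\langle dF,e\rangle$ with $e\in\cN$ descend to
holomorphic $1$-forms on a finite covering of $X$, so they vanish.
Hence $e=0$.

\emph{Step 1. The Gauss map.}
Let $p\ge1$ be the generic rank of $dF$. Consider the holomorphic
$p$-form $\Theta=dF\wedge\dots\wedge dF$ with values in the Hilbert
space $\Lambda^p\cH$. Near a general point, $F$ factors through a
submersion to $\CC^p$. So the scalar forms $\langle\Theta,e\rangle$
generate a subsheaf of rank one in $\Omega^p_{\wt X}$. This sheaf
is coherent by the strong Noether property, and it is invariant
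under $\pi_1(X)$. Thus it descends to a subsheaf
$L_0\subset\Omega_X^p$.

Blowing up changes neither $\pi_1(X)$ nor our assumptions. By
Hironaka's principalization theorem, we may therefore assume that
$L_0$ is invertible; this persists under further blow-ups. Then
locally
\begin{equation}\label{theta}
\Theta=\theta\otimes g,
\end{equation}
where $\theta$ is a holomorphic $p$-form generating $L_0$, and $g$
is a nowhere vanishing holomorphic map to $\Lambda^p\cH$. The forms
$$
\om_F=dd^c\|F\|^2,\qquad \si=dd^c\log\|g\|^2
$$
are well defined, smooth, closed and semipositive on $X$. Where
$dF$ has rank $p$, the form $\si$ is the pull-back of the
Fubini--Study form under the Gauss map $x\mapsto dF(T_x\wt X)$.

Let $q\le p$ be the generic rank of $\si$. Let $X_0\subset X$ be
the complement of a divisor outside which $dF$ and $\si$ have
ranks $p$ and $q$. Its preimage $\wt X_0$ in $\wt X$ is connected.
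Fix a K\"ahler form $\om$ on~$X$.

\emph{Step 2. We have $q=p$.}
If $q=0$, then $dF(T_x\wt X)$ does not depend on $x\in\wt X_0$,
contrary to~$(*)$. Suppose that $0<q<p$. For $x\in\wt X_0$ put
$\cN_x=dF(\Ker\si_x)$; this space has dimension $p-q$. By $(*)$,
we get a contradiction if $\cN_x$ is locally constant.

We recall why the fibres of the Gauss map have affine images.
Locally, the image of $F$ is the graph of a holomorphic map $\psi$
from an open subset of $\CC^p$ to a Hilbert space. The Gauss map
becomes $D\psi$, and its fibres are tangent to the kernel of
$D^2\psi$. Let $\xi,\xi'$ be vector fields in this kernel and
$\zeta$ a constant vector. Differentiating $D^2\psi(\xi,\xi')=0$
along $\zeta$ gives $D^3\psi(\xi,\xi',\zeta)=0$. Differentiating
$D^2\psi(\xi,\zeta)=0$ along $\xi'$ then gives
$D^2\psi(D_{\xi'}\xi,\zeta)=0$. So the fibres are totally geodesic
in $\CC^p$, and $\psi$ is affine on each of them. Consequently,
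there are local coordinates
$(s,z,t)\in\CC^q\times\CC^{p-q}\times\CC^{n-p}$ on $\wt X_0$ such
that the Gauss map depends only on $s$ and
$$
F=a(s)+\sum_jz_jb_j(s).
$$
The vectors $b_j(s)$ form a basis of $\cN_x$. Let $P_s$ be the
orthogonal projection onto~$\cN_x^\perp$.

On $T_xX/\Ker\si_x$, consider the Hermitian form
$\xi\mapsto\dist(dF(\xi),\cN_x)^2$. Its trace with respect to
$\si$ is a smooth positive function on $X_0$, which we denote by
$w^2$. Fix $s$, and change the coordinates $s_i$ linearly so that
they are orthonormal for $\si$ at $s$. Then
\begin{equation}\label{w}
w^2=\sum_i\Bigl\|P_s\partial_ia+\sum_jz_jP_s\partial_ib_j\Bigr\|^2.
\end{equation}
So $w$ is psh along the leaves $\{s=\mathrm{const}\}$. This means
that $dd^cw\wedge\beta\ge0$ for the closed positive form
$\beta=\si^q\wedge\om^{n-q-1}$.

Let $\lambda_1,\dots,\lambda_q$ be the non-zero eigenvalues of
$\si$ with respect to $\om$; they are bounded. Since $dF$ is
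bounded, $w^2\le C\sum\lambda_i^{-1}$. Also
$|\beta|_\om\le C\prod\lambda_i$. Therefore the form $w^2\beta$ is
bounded on $X_0$. For a smooth real function $\chi$ with compact
support in $X_0$, integrate $\chi^2w\,dd^cw\wedge\beta\ge0$ by
parts and apply the Cauchy--Schwarz inequality. This gives
$$
\int\chi^2\,i\partial w\wedge\bar\partial w\wedge\beta
\le4\int w^2\,i\partial\chi\wedge\bar\partial\chi\wedge\beta
\le C'\int|d\chi|_\om^2\,\om^n.
$$
A divisor has zero Newtonian capacity, so there are such functions
$\chi_k$ with $\chi_k\to1$ on $X_0$ and
$\int|d\chi_k|_\om^2\,\om^n\to0$. Hence $w$ is constant along the
leaves. By \eqref{w}, $P_s\partial_ib_j=0$ for all $i,j$. Thus
$\cN_x$ is locally constant, as required.

\emph{Step 3. The group $\Ga$ acts properly on the image of $F$.}
For $x\in\wt X_0$, let $Y_x$ be the germ at $F(x)$ of the
$p$-dimensional submanifold of $\cH$ that is the image of a small
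neighbourhood of $x$. Let $Y$ be the set of all these germs, with
the topology in which the local images are open charts. It is
Hausdorff by the identity theorem. So $Y$ is a connected complex
manifold with an immersion $\iota\colon Y\to\cH$, and
$x\mapsto Y_x$ is a surjective submersion $\wt X_0\to Y$. The
group $\Ga$ acts on $Y$ by isometries of the induced Riemannian
metric. The action is faithful because the closed affine span of
$\iota(Y)$ is~$\cH$.

By the Myers--Steenrod theorem, the closure $\Lambda$ of $\Ga$ in
the isometry group of $Y$ is a Lie group acting properly. The
adjoint representation of $\Ga$ on the Lie algebra of $\Lambda$
has finite image. So a subgroup $\Ga_1$ of finite index
centralizes $\Lambda_0$.

Let $\lambda\in\Lambda_0$ and write $\lambda=\lim\ga_k$ with
$\ga_k\in\Ga$. The affine isometries $\ga_k$ converge pointwise on
$\iota(Y)$, and hence on $\cH$. Their limit $\bar\lambda$ is an
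affine isometric map that commutes with $\Ga_1$ and satisfies
$\bar\lambda\iota=\iota\lambda$. The holomorphic map
$E=\bar\lambda F-F$ satisfies $E(\ga x)=\tau(\ga)E(x)$ for all
$\ga$ in the preimage of $\Ga_1$ in $\pi_1(X)$. So $\|E\|^2$ is a
psh function on a compact covering of $X$ and is constant. Then
$dd^c\|E\|^2=0$, and $E$ itself is constant. By $(*)$, $E=0$.
Thus $\iota\lambda=\iota$, and $\lambda=1$ because the points of
$Y$ are germs. We conclude that $\Lambda$ is discrete, so $\Ga$
acts properly discontinuously on~$Y$.

\emph{Step 4. The foliation $\Ker dF$ is a fibration.}
Consider the induced map $\alpha\colon X_0\to Y/\Ga$. Over the
image of the set where $\Ga$ acts freely, which is open and of
full measure, $\alpha$ is a submersion and $\om_F^p$ is the
pull-back of a volume form. Since
$\int_X\om_F^p\wedge\om^{n-p}<\infty$, Fubini's theorem shows that
almost every fibre of $\alpha$ has finite volume. The fibres are
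closed in $X_0$. By Bishop's theorem \cite{Bi}, those of finite
volume have analytic, hence algebraic, closures in $X$. So the
leaf of $\Ker dF$ through almost every point is algebraic.

The Chow variety of $X$ has countably many components. Hence the
foliation is defined by a dominant rational map $\phi$ from $X$ to
a projective manifold $Z$ of dimension $p$, with irreducible
general fibre. After blowing up $X$, we may assume that $\phi$ is
a morphism.

\emph{Step 5. The manifold $X$ is not special.}
Choose a non-empty affine open set $Z_0\subset Z$ over which
$\phi$ is smooth with connected fibres. There $F$ factors locally
through $\phi$, so $\om_F$ and $\si$ descend to $Z_0$. By Step~2,
we can shrink $Z_0$ so that both forms are positive definite. The
volume form $\nu=\om_F^p$ on $Z_0$ defines a metric on the
canonical bundle $K_{Z_0}$ whose curvature is $\si>0$. By
H\"ormander's $L^2$ theorem on the Stein manifold $Z_0$
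\cite[Ch.~VIII]{De}, for large $k$ the sections
$u\in H^0(Z_0,K_{Z_0}^k)$ such that
\begin{equation}\label{L2}
\int_{Z_0}|u|^2\nu^{1-k}<\infty
\end{equation}
generate the $1$-jets at a given point.

In the notation of \eqref{theta}, write locally
$\phi^*u=f\theta^k$. The function $f$ is holomorphic on
$\phi^{-1}(Z_0)$. Up to a constant factor,
$\phi^*\nu=\|g\|^2\,\theta\wedge\bar\theta$. All fibres over $Z_0$
have the same volume, so \eqref{L2} gives
$$
\int_{\phi^{-1}(Z_0)}|f|^2\,\|g\|^{2-2k}\,|\theta|_\om^2\,\om^n<\infty.
$$
Since $\|g\|$ is continuous and positive, the $p$-form $f\theta$
is locally square integrable near $X\setminus\phi^{-1}(Z_0)$.
Hence it extends holomorphically. The extension is a section of
the saturation $L$ of $L_0$ in $\Omega_X^p$, which is an
invertible sheaf. Therefore $\phi^*u=(f\theta)\theta^{k-1}$ extends
to a global section of $L^k$. The quotients of these sections
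contain $p$ algebraically independent functions. So
$\kappa(L)\ge p$, which contradicts (S1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amen}]
We argue by induction on $\dim X$. Let $\Ga$ be an amenable
quotient of $\pi_1(X)$. If $b_1=0$ for all finite \'etale
coverings of $X$, then $\Ga$ has property~(T) by
Proposition~\ref{propT}. Being amenable, it is finite.

Otherwise, by (S1), we may pass to a finite covering and assume
that the Albanese variety $A$ has positive dimension. A very
general fibre $\Phi$ is special and has smaller dimension than
$X$. By induction, the image of $\pi_1(\Phi)$ in $\Ga$ is
virtually abelian; it is also finitely generated. It follows from
\eqref{exact} that $\Ga$ is virtually polycyclic. So $\Ga$ is
linear by the Auslander--Swan theorem, and (S3) shows that it is
virtually abelian.
\end{proof}

\section{Fundamental groups of Oka manifolds}\label{OKA}

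Recall that a connected complex manifold $X$ is \emph{Oka} if, for
every $m$, each holomorphic map from a neighbourhood of a compact
convex set in $\CC^m$ to $X$ can be approximated uniformly on that
set by entire maps. This class contains Gromov's elliptic
manifolds and the Stein manifolds with the density property, and
every Oka manifold is strongly dominable \cite{Fo}. We use only
the last property.

\begin{thm}\label{oka}
Let $X$ be a strongly dominable manifold, for example, an Oka
manifold.

\emph{(A)} If $X$ is Stein, compact K\"ahler or quasi-projective,
then every finitely generated subgroup of $\pi_1(X)$ has
subexponential growth. In particular, $\pi_1(X)$ is amenable.

\emph{(B)} If $X$ is projective, then $\pi_1(X)$ is virtually
abelian.
\end{thm}

\begin{proof}
The universal covering of $X$ is Liouville, so (A) follows from
Theorem~\ref{cover}. If $X$ is projective, then it is special by
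(S2), and (B) follows from (A) and Theorem~\ref{amen}.
\end{proof}

\begin{co}\label{iitaka}
A projective manifold whose universal covering is biholomorphic to
$\CC^n$ has a finite \'etale covering that is an abelian variety.
\end{co}

\begin{proof}
By Theorem~\ref{oka}(B), some finite covering $X$ has free abelian
fundamental group. The Albanese map $X\to A$ induces an
isomorphism of fundamental groups. Both spaces are aspherical, so
this map is a homotopy equivalence; in particular, it has degree
one. A K\"ahler class of $X$ is the pull-back of a class on $A$,
so no curve is contracted. A finite birational morphism onto a
smooth variety is an isomorphism.
\end{proof}

\begin{rem}
I do not know whether the groups in Theorems~\ref{main}
and~\ref{cover} must have polynomial growth. Theorem~\ref{oka}(B)
and Corollary~\ref{iitaka} are proved here only for projective
manifolds, because this is the setting of \cite{CC}.
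\end{rem}

The following examples show the role of the hypotheses.

\begin{exm}
Let $\Ga$ be a finitely generated torsion-free nilpotent group,
and let $G$ be the complexification of its real Malcev completion.
Then $G/\Ga$ is a homogeneous Stein manifold \cite{GH} with
fundamental group $\Ga$. So `nilpotent' cannot be replaced by
`abelian' in Theorem~\ref{homog}, and Theorem~\ref{oka}(B) does
not hold for Stein manifolds.
\end{exm}

\begin{exm}
Let $\Ga$ be a cocompact lattice in $\SL_2(\CC)$. The quotient
$\SL_2(\CC)/\Ga$ is a compact homogeneous Oka manifold with Stein
universal covering, and $\Ga$ has exponential growth. So the
K\"ahler assumption cannot be omitted.
\end{exm}

\begin{exm}
Let $a\ne b$ be points of $\R^2$, and consider the tube
$$
X=\R^2+i(\R^2\setminus\{a,b\})\subset\CC^2.
$$
It is K\"ahler, and $\pi_1(X)$ is free of rank two. Let
$z=x+iy\in X$ and $v\in\R^2$. If the real line $y+\R v$ misses $a$
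and $b$, then the complex line $z+\CC v$ lies in $X$ and lifts to
the universal covering. This condition is open in $z$ and holds
for two independent vectors $v$. Hence every psh function on the
universal covering that is bounded above is locally constant, and
the covering is Liouville. So $\om$-convexity cannot be omitted
from Theorem~\ref{main}.
\end{exm}

\end{document}
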